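# Deterministic Algorithms for Low Codimension Components of Varieties Defined by Constant Depth Circuits

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $f_1,\dots,f_m$ be rational polynomials given by a constant depth circuit of size $s$. We give a deterministic algorithm that finds all irreducible components of codimension at most $c$ of their common zero set, with multiplicities, in time $s^{c^2\,\mathrm{polylog}\,s}$. Complete factorization is the case $m=c=1$. We also decide deterministically whether the $f_j$ have a common zero in time $s^{m\,\mathrm{polylog}\,s}$. Under the Exponential Time Hypothesis, this is optimal up to the polylogarithmic factor in the exponent.

Both results come from a direct product lower bound for constant depth circuits. It shows that a sum of $c+1$ copies of a small generator still works after $c$ variables have been eliminated from the equations.

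## 1 Introduction

Derandomizing the factorization of general algebraic circuits is equivalent to derandomizing polynomial identity testing (PIT) [KSS15]. For constant depth circuits, the lower bound of Limaye, Srinivasan and Tavenas [LST21] made unconditional results possible. Kumar, Ramanathan and Saptharishi [KRS24] used it to find all constant degree factors of such a circuit in deterministic subexponential time, and they handled sparse inputs in quasipolynomial time. Bhattacharjee et al. [BKRSS25] removed the restriction on the degree of the factors. Later work showed that the factors have small constant depth circuits [BKRRSS25], and that finding them reduces to whitebox PIT [BKRRSS26].

Geometrically, these algorithms find the components of codimension one of a variety. We ask for components of higher codimension. The general algorithms for decomposing a variety in $\mathbb C^n$ take time exponential in $n$. This includes the classical ones [Chi84, Gri84] and the recent constant depth computation of Chow forms [AGOS26]. Variety evasive subspace families [Guo21, AG26] derandomize the choice of a linear section, but their size is governed by the degree of the variety, which can be exponential in its codimension.

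One could eliminate $c$ variables using the constant depth resultants of Andrews, Garg and Schost [AGS26], and then run a PIT algorithm. The resulting circuits have size exponential in $c$, so with [LST21] the time is doubly exponential in $c$. Even a quasipolynomial PIT algorithm, used in this way, gives time $\exp((c\log s)^C)$ with $C$ depending on the depth. We avoid this loss by analysing the equations before elimination.

### 1.1 Our Results

The bit-complexity of a circuit is its size plus the total length of its constants. Hidden constants may depend on the depth. Chow forms and multiplicities are recalled in Section 2.4.

**Theorem 1.1 (Low codimension components).** *Let $\Delta$ be a constant. There is a deterministic algorithm whose input is an integer $c\ge1$ and a circuit of depth $\Delta$ and bit-complexity $s$ computing $f_1,\dots,f_m\in\mathbb Q[x_1,\dots,x_n]$, not all zero. In time*
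$$s^{\,c^2(\log s)^{O(1)}}$$
*it outputs every $\mathbb Q$-irreducible component of $V(f_1,\dots,f_m)\subseteq\mathbb C^n$ of codimension at most $c$, with its multiplicity. Each component is given by a constant depth circuit of bit-complexity $s^{O(c^2)}$ for its Chow form.*

For $m=c=1$, the Chow forms are the homogenized irreducible factors of $f_1$, with their usual multiplicities. Interpolating those of degree at most $d$ recovers both main theorems of [KRS24]. The running time stays quasipolynomial for polylogarithmic $c$. For $s=\mathrm{poly}(n)$, it is $2^{n^{1-\Omega(1)}}$ for all $c\le n^{1/2-\Omega(1)}$.

To decide whether there is a solution at all, a nearly linear exponent suffices.

**Theorem 1.2 (Nullstellensatz for few equations).** *For $f_1,\dots,f_m$ as above, one can decide deterministically whether they have a common complex zero in time $s^{\,m(\log s)^{O(1)}}$.*

Every component of $V(f_1,\dots,f_m)$ has codimension at most $m$, so Theorem 1.1 also gives the following.

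**Corollary 1.3.** *The full irreducible decomposition of $V(f_1,\dots,f_m)$ over $\mathbb Q$, and hence its dimension, can be computed deterministically in time $s^{\,m^2(\log s)^{O(1)}}$.*

To our knowledge, these bounds are new for growing $c$ and $m$ even when the inputs are explicit cubics. Two natural strengthenings meet obstacles.

**Proposition 1.4.** *The following hold already for sparse inputs.*

1. *Under the Exponential Time Hypothesis (ETH), the running times in Theorems 1.1 and 1.2 cannot be improved to $2^{o(c)}\mathrm{poly}(s)$ and $2^{o(m)}\mathrm{poly}(s)$.*
2. *Computing the length of the local ring at a component of codimension two, instead of the multiplicity, is at least as hard as identity testing for symbolic determinants.*

The bound one would like in Theorem 1.1 is therefore $s^{c\,\mathrm{polylog}\,s}$. We reach this form in Theorem 1.2. For decomposition we fall short by a factor of $c$ in the exponent.

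**Field dependence.** We work over $\mathbb Q$ and use $\mathbb C$ in the analysis. The proofs use logarithms and divide by multiplicities, and we claim nothing in positive characteristic.

### 1.2 Proof Overview

Call a hypersurface *basic* if it has the form $\{x:\exists y\in\mathbb C^c,\ g(x,y)=0\}$, where the system $g$ has a small constant depth circuit. We construct a generator with $(c+1)\,\mathrm{polylog}\,s$ variables whose image lies in no basic hypersurface, and in no limit of basic hypersurfaces.

**A direct product bound.** The generator is a sum of $K=c+1$ independent copies of the Kabanets–Impagliazzo generator [KI04] for a hard polynomial $\omega$. If it fails, then $\Omega=\omega(x^{(1)})+\dots+\omega(x^{(K)})$ is a coordinate of a solution of a small system in $K$ unknowns, or a limit of such coordinates. A residue formula then writes $\Omega^K$ as a sum of about $s^{O(K)}$ quotients of *small* constant depth circuits. We show that many more terms are needed.

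Our rank measure is a two-block form of shifted partial derivatives. The irrational imbalance between the blocks is due to [LST21], and it was carried over to shifted partials in [AGKST23]. See also the recent bound for homogeneous depth five circuits [Ope26]. With one copy, the construction is an ordinary hitting set. We make no claim of priority for that case or for its consequence for a single polynomial. Our contribution is the passage to growing $c$.

**From the generator to components.** Canny's perturbed resultant [Can90] gives a polynomial divisible by the Chow forms we want, and its zero set is a limit of basic hypersurfaces. Such limits are closed under taking discriminants, at the cost of roughly doubling $c$. Taking discriminants twice and applying a theorem of Zariski yields an explicit plane on which all factors stay irreducible. We factor on this plane, lift the factors, and discard the spurious ones.

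### Organization of the paper

Section 2 collects standard facts, and Section 3 constructs the generator. Section 4 uses it for factoring. Section 5 proves Theorems 1.1 and 1.2, and Section 6 lists open problems. Proposition 1.4 is proved in Appendix A.

## 2 Notation and preliminaries

Circuits have unbounded fan-in and may have several outputs. Their sum gates compute linear combinations. The size counts variables, gates and wires, so a circuit of size $s$ and depth $\Delta$ has degree at most $s^\Delta$.

We write $P_{\rm top}$ for the top homogeneous component of $P$, and $P_{\rm red}$ for its squarefree part. Limits of points are Euclidean. Limits of polynomials are coefficientwise, with bounded degree. Logarithms in parameters have base two.

### 2.1 Interpolation and dense algorithms

Suppose $P$ has degree at most $E$ in $r$ of its variables. Each coefficient with respect to these variables is an efficiently computable linear combination of $(E+1)^r$ evaluations. We use this to extract coefficients, derivatives and homogeneous components, adding only a constant to the depth.

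We also use two deterministic algorithms for dense inputs. Bivariate polynomials over $\mathbb Q$ can be factored in polynomial time [Kal85]. Real solvability of $m$ equations of degree $D$ in $\nu$ variables can be decided in time $(mD)^{O(\nu)}$ times a polynomial in the coefficient length [Ren92]. Splitting into real and imaginary parts gives the same bound for complex solvability.

### 2.2 Zero sets and their perturbations

**Fact 2.1 (Bézout and Bertini, see [Hei83]).** *The degrees of the components of a set defined by polynomials of degree at most $D$ in $K$ variables sum to at most $D^K$. Linear projections do not increase degree. A component of $V(g_1,\dots,g_m)$ of codimension $k$ is also a component of the zero set of $k$ generic linear combinations of the $g_j$.*

**Fact 2.2 (Hurwitz).** *Suppose $h$ vanishes at a point $p$ of an algebraic set $Y$, but on no component of $Y$. If $h_j\to h$, then $p$ is a limit of points $p_j\in Y\cap V(h_j)$.*

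This follows from the one-variable theorem, applied along a curve through $p$.

**Theorem 2.3 (Logarithmic residue [GH78, Ch. 5], [AY83]).** *Let $g_1,\dots,g_K$ be polynomials in $x$ and $y\in\mathbb C^K$. Let $y^0$ be an isolated zero of $g(x^0,\cdot)$ whose local algebra has dimension $\mu$. Take a small ball $U$ around $y^0$ and the compact cycle $\Gamma=\{y\in U:|g_i(x^0,y)|=\eta_i\text{ for all }i\}$, for small generic $\eta_i>0$. For $x$ near $x^0$, the system $g(x,\cdot)$ has $\mu$ zeros $p$ in $U$, counted with multiplicity. Moreover, for holomorphic $\psi$,*
$$\sum_p\psi(p)=\frac1{(2\pi i)^K}\int_\Gamma\psi(y)\,\frac{\det(\partial g/\partial y)(x,y)}{g_1(x,y)\cdots g_K(x,y)}\,dy .$$

**Theorem 2.4 (Zariski, see [Dim92, Ch. 4]).** *Let $\Sigma\subset\mathbb C^n$ be a reduced hypersurface, and let a line $\ell$ meet it in exactly $\deg\Sigma$ distinct points. Then $\pi_1(\ell\setminus\Sigma)\to\pi_1(\mathbb C^n\setminus\Sigma)$ is surjective.*

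### 2.3 Resultants

The resultant of $k$ forms $h_1,\dots,h_k$ of degree $D$ in $k$ variables vanishes exactly when they have a common nonzero root. It is homogeneous of degree $D^{k-1}$ in each form, and $\mathrm{Res}(y_1^D,\dots,y_k^D)=1$. We need two product formulas [CLO05, Ch. 3–4], in which zeros are repeated according to multiplicity.

* **(P1)** If $k$ forms in $k+1$ variables have finitely many projective zeros $p=(p_0:\dots:p_k)$, then the resultant of the forms $h_i(y_1,\tau y_1,y_2,\dots,y_k)$ is a nonzero constant times $\prod_p(p_1-\tau p_0)$.
* **(P2)** If the resultant $\rho$ of $h_1,\dots,h_{k-1}$ restricted to $y_k=0$ is nonzero, then $\mathrm{Res}(h_1,\dots,h_k)=\rho^D\prod_p h_k(p)$. Here $p$ runs over the zeros of $h_1,\dots,h_{k-1}$ with $y_k=1$.

Constant depth circuits of size $D^{\mathrm{poly}(k)}$ for the resultant are due to [AGS26]. We need an explicit exponent.

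**Lemma 2.5.** *For $D\ge2$, a circuit of depth $O(1)$ over $\mathbb Q$ for this resultant can be constructed in time $(kD)^{O(k^2)}$.*

(See Appendix A for the proof.)

### 2.4 Chow forms and multiplicities

Let $Z\subset\mathbb P^n$ have pure codimension $k\ge1$, and let $\hat Z\subset\mathbb C^{n+1}$ be its cone. For $v=(v_1,\dots,v_k)\in(\mathbb C^{n+1})^k$ and $y\in\mathbb C^k$, write $y\cdot v=\sum y_iv_i$. Set
$$A(Z)=\{v:\ y\cdot v\in\hat Z\text{ for some }y\ne0\}.$$

**Fact 2.6 ([GKZ94, §3.2]).** *The set $A(Z)$ is a hypersurface, and it is irreducible if $Z$ is. Its squarefree equation $\mathrm{Ch}_Z$, the Chow form, is homogeneous in each $v_i$, and*
$$\hat Z=\{x:\ \mathrm{Ch}_Z(x,w_2,\dots,w_k)=0\text{ for all }w\}.$$

This correspondence commutes with automorphisms of $\mathbb C$. Hence $Z$ is defined and irreducible over $\mathbb Q$ exactly when $\mathrm{Ch}_Z$ is, up to a scalar. The Chow form of an affine variety means that of its projective closure.

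Let $Z$ be a complex component of $V(f_1,\dots,f_m)$ of codimension $k$, and let $\mathcal O$ be the local ring of the ambient space along $Z$. The *multiplicity* of $Z$ is the length of $\mathcal O/(g_1,\dots,g_k)$, where $g_i=\sum_j\lambda_{ij}f_j$ and the $\lambda_{ij}\in\mathbb C$ are algebraically independent. This is the Hilbert–Samuel multiplicity of the ideal $(f_1,\dots,f_m)\mathcal O$ [Mat86, Theorems 14.13, 14.14, 17.11]. Conjugate components have the same multiplicity, and we assign it to their union.

## 3 A generator that avoids projections

**Definition 3.1 (Basic and tame sets).** Fix parameters $(c,s,\Delta)$. A possibly empty algebraic set $Y\subset\mathbb C^n$ of pure codimension $r\ge1$ is *basic* if
$$Y=\{x:\ \exists y\in\mathbb C^c,\ g_1(x,y)=\dots=g_m(x,y)=0\},$$
where the $g_j$ are computed by a circuit over $\mathbb C$ of size $s$ and depth $\Delta$.

A set $\Sigma\subset\mathbb C^n$ is *$r$-tame* if, for every finite subset and every $\eta>0$, some basic set of codimension $r$ comes within $\eta$ of each point of the subset. A polynomial is *tame* if it is nonzero and its zero set is $1$-tame.

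**Lemma 3.2 (Compactness).** *Let $\Sigma$ be $r$-tame. There are basic sets $Y_j$ of codimension $r$ and an algebraic set $Y^*$ of codimension at least $r$ with two properties. Every point of $\Sigma$ is a limit of points $p_j\in Y_j$, and every accumulation point of such points, along any subsequence of the $Y_j$, lies in $Y^*$.*

*If $r=1$, we may take $Y_j=V(P_j)$ and $Y^*=V(P^*)$, where $P_j\to P^*\ne0$ and $\deg P_j\le s^{\Delta(c+1)}$.*

*Proof.* Choose $Y_j$ within $1/j$ of the first $j$ points of a countable dense subset of $\Sigma$. The $Y_j$ have bounded degree by Fact 2.1. So for each set of $n-r+1$ coordinates, a nonzero polynomial of bounded degree in these coordinates vanishes on $Y_j$. Scale these polynomials to unit norm, and pass to a subsequence on which they all converge. Their limits define $Y^*$, which has dimension at most $n-r$.

For $r=1$, use the squarefree equation $P_j$ of $Y_j$. Its degree is the number of points of $Y_j$ on a generic line. Each such point is the image of a component of a system in $c+1$ variables, so Fact 2.1 gives the bound. ∎

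**Theorem 3.3 (The generator).** *Let $\Delta$ be a constant and let $n,c\le s$. In time $s^{\mathrm{polylog}\,s}$ one can compute an integer polynomial map $\mathcal G:\mathbb C^\nu\to\mathbb C^n$ with $\nu=(c+1)\,\mathrm{polylog}\,s$, whose degree and coefficient length are $\mathrm{polylog}\,s$, and which has the following property. Every $1$-tame set lies in the zero set of a polynomial $P$ of degree at most $s^{\Delta(c+1)}$ such that $P\circ\mathcal G\neq0$.*

Evaluating $\mathcal G$ on a grid of side $3s^{\Delta(c+1)}\deg\mathcal G+1$ gives the following.

**Corollary 3.4.** *In time $s^{(c+1)^2\mathrm{polylog}\,s}$ one can compute a set $\mathcal H\subset\mathbb Z^n$ that is not contained in any union of three $1$-tame sets. Its coordinates have $(c+1)\,\mathrm{polylog}\,s$ bits.*

### 3.1 The rank measure

Fix a constant depth $\Delta_1$ and a sufficiently large integer $\theta$. Put
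$$d=(4\theta)^{5^{2\Delta_1+2}},\qquad N=Cd^2,\qquad w^*=(\lfloor\sqrt2\,d\rfloor,\ d),$$
where $C$ is a large absolute constant. Let $B\le N$ be an integer within $1$ of $N/(2^{\sqrt2}-1)$.

For $K\ge1$, take $K$ blocks of variables $x^{(1)},\dots,x^{(K)}$. Each block consists of $N$ variables $\xi$ and $N$ variables $\zeta$. The *bidegree* of a monomial is the pair of its total degrees in $\xi$ and in $\zeta$. Define $I(a,b)=\sqrt2\,b-a$, so that $0\le I(w^*)<1$. Since $|2b^2-a^2|\ge1$, every nonzero bidegree satisfies
$$|I(a,b)|\ge\frac1{2(a+b)}.\tag{1}$$

For $0\le(a,b)\le Kw^*$, let $V_{(a,b)}$ be the space of forms of bidegree $(KN-a,\,KB+b)$. Increasing $a$ or $b$ by one multiplies its dimension by
$$\frac{KN-a}{2KN-a-1}=\tfrac12\bigl(1+O(d/N)\bigr)\quad\text{or}\quad\frac{KN+KB+b}{KB+b+1}=2^{\sqrt2}\bigl(1+O(d/N)\bigr),$$
respectively. There are at most $3Kd$ such steps, so for large $C$,
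$$2^{I(w)-K}\le\frac{\dim V_w}{\dim V_0}\le2^{I(w)+K}\qquad(0\le w\le Kw^*).\tag{2}$$

A form $g$ of bidegree $w$ acts as the operator $g(\partial_\xi,\zeta):V_0\to V_w$. All operators of this kind commute.

Let $\psi$ be holomorphic near $x^0$, and let $g$ be the component of bidegree $Kw^*$ of its Taylor series at $x^0$. We define
$$\mathrm{rk}(\psi;x^0)=\frac{\operatorname{rank}\bigl(g(\partial_\xi,\zeta):V_0\to V_{Kw^*}\bigr)}{\dim V_0}.$$
This measure is subadditive in $\psi$. Upper bounds on it are preserved under limits of the Taylor coefficients.

### 3.2 A hard polynomial

**Lemma 3.5.** *In time $2^{O(N)}$ one can compute an integer form $\omega$ of bidegree $w^*$ in one block, with $O(N)$-bit coefficients, such that $\Omega=\sum_{j\le K}\omega(x^{(j)})$ satisfies*
$$\mathrm{rk}(\Omega^K;x^0)\ge(11N)^{-2K}\quad\text{for all }K\text{ and }x^0.$$

*Proof.* First take $K=1$. Put $M=\dim V_0\le2^{4N}$ and $M'=\dim V_{w^*}$. By (2), $M'\ge M/2$. For a subspace $W\subseteq V_0$, let $W^+$ be the span of its images under all monomials of bidegree $w^*$. We claim that
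$$\delta(W):=\frac{\dim W}{M}-\frac{\dim W^+}{M'}\le0.$$
We have $\delta(W_1+W_2)+\delta(W_1\cap W_2)\ge\delta(W_1)+\delta(W_2)$, so the sum of all maximizers of $\delta$ is a maximizer. This sum is invariant under $GL_N\times GL_N$, which acts irreducibly on $V_0$. It is therefore $0$ or $V_0$. Since $V_0^+=V_{w^*}$, both have $\delta=0$, and the claim follows.

We now increase the rank greedily, as in the comparison of commutative and noncommutative rank [FR04]. Start with $\omega=0$, and let $r$ denote the rank of the current operator. Suppose that a monomial $\mathfrak m$ does not map $\ker\omega$ into $\operatorname{im}\omega$. In suitable bases, some minor of order $r+1$ of $\omega+t\mathfrak m$ then has a nonzero linear term in $t$. So some $t\in\{1,\dots,r+2\}$ increases the rank.

After at most $M$ steps, $(\ker\omega)^+\subseteq\operatorname{im}\omega$. The claim gives $r/M'\ge1-r/M$, and hence $r\ge M/3$.

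Now let $K$ be arbitrary. The relevant Taylor component of $\Omega^K$ is $\Omega^K$ itself. Restrict its operator to forms of bidegree $(N,B)$ in every block, and keep the part of the output in which every block has moved by $w^*$. The result is $K!\,\omega^{\otimes K}$, which has rank at least $(M/3)^K$.

Finally, the entropy bounds on binomial coefficients give, for $b\in\{N,B\}$,
$$\binom{K(N+b)}{Kb}\le\Bigl((N+b+1)\binom{N+b}{b}\Bigr)^K\le\Bigl(6N\binom{N-1+b}{b}\Bigr)^K.$$
So with $K$ blocks we have $\dim V_0\le(36N^2M)^K$, and the lemma follows. ∎

### 3.3 Small circuits have exponentially small rank

The bound in the next lemma decays exponentially in $K$, although the circuit may mix the blocks arbitrarily.

**Lemma 3.6.** *Let $q$ and $g$ be computed by a circuit of depth $\Delta_1$ and size at most $2^{\theta/4}$. If $g(x^0)\neq0$, then $\mathrm{rk}(q/g;x^0)\le2^{-K\theta/2}$.*

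*Proof.* Assume $q\neq0$, and delete all gates that compute zero. By taking limits, we may assume that no gate vanishes at $x^0$. Translate $x^0$ to the origin.

Write each product gate, and the final quotient, as the exponential of a linear combination of logarithms. Then $q/g$ is obtained from affine forms by linear combinations and *univariate gates* $u\mapsto\phi(u-u(0))$, where $\phi$ is a power series. There are $S\le2^{\theta/4}+3$ univariate gates, arranged in at most $2\Delta_1+2$ layers.

Call a form of bidegree $w$ *thin* if $|I(w)|\ge\theta$. We build an ideal $J$ generated by thin forms. Call a series *$L$-good* if, for every $\delta$, its homogeneous component of degree $\delta$ lies in $J^{\lfloor\delta/L\rfloor}$. Affine forms are $2$-good. Goodness survives linear combinations, increasing $L$, and enlarging $J$.

Consider a univariate gate whose input $u$ is $L$-good. There are at most $L^2$ bihomogeneous components $u_w$ of degree strictly between $0$ and $L$. By (1), each power $u_w^{2\theta L}$ is thin. Add these powers to $J$.

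The degree $\delta$ part of the output is a linear combination of products of nonconstant components of $u$. In one such product, let the factors of degree at least $L$ have total degree $\delta_1$, and let the others have total degree $\delta_2$.

* The first kind supply at least $\delta_1/(2L)$ factors of $J$, because $\lfloor t\rfloor\ge t/2$ for $t\ge1$.
* If $u_w$ occurs $n_w$ times, the second kind supply $\sum_w\lfloor n_w/(2\theta L)\rfloor\ge\delta_2/(2\theta L^2)-L^2$ factors of $J$.

So the product lies in $J^\kappa$ with $\kappa\ge\delta/(2\theta L^2)-L^2$. For $\delta\ge4\theta L^4$, this is at least $\delta/(4\theta L^2)$. Hence the output is $4\theta L^4$-good.

By induction, everything in layer $i$ is $(4\theta)^{5^i}$-good. Thus $q/g$ is $d$-good, and $J$ has at most $Sd^2$ generators.

The component of bidegree $Kw^*$ has degree at least $2Kd$, so it lies in the bihomogeneous ideal $J^{2K}$. Among any $2K$ generators, some $K$ have the same sign of $I$. The component is therefore a sum of at most $(Sd^2)^K$ products $h_1h_2$ of bihomogeneous forms, where the bidegree of $h_1$ has $|I|\ge K\theta$.

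Since $I(Kw^*)<K$, one of $h_1,h_2$ has a bidegree $w$ with $I(w)\le K-K\theta$. The operator of $h_1h_2$ factors through $V_w$. By (2),
$$\mathrm{rk}(q/g;x^0)\le(4Sd^2\,2^{-\theta})^K\le2^{-K\theta/2}.\qquad∎$$

### 3.4 Solutions of small systems

**Lemma 3.7.** *Let $x$ denote the $2KN$ variables above, and let $y=(z,y_1,\dots,y_{K-1})$. Let $g_1,\dots,g_m\in\mathbb C[x,y]$ have degree at most $D$ and a circuit of depth $\Delta_1-3$ and size $S$, where $SKD\le2^{\theta/5}$. Suppose the projection of $V(g)$ to the coordinates $(x,z)$ is $V(Q)$, with $Q\neq0$.*

*Then for generic $x^0$, the roots $z=\varphi(x)$ of $Q$ are holomorphic near $x^0$, and every linear combination $\psi$ of their $K$-th powers satisfies*
$$\mathrm{rk}(\psi;x^0)\le(6K^3D^2d)^K\,2^{-K\theta/2}.$$

*Proof.* For generic $x^0$, the distinct roots are holomorphic and take distinct values at $x^0$. The coordinate $z$ is constant on each component of $V(g(x^0,\cdot))$. So there are at most $D^K$ roots.

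*A square system.* Let $\Sigma$ be a component of $V(Q)$ that dominates the $x$-space. Choose a component $Z$ of $V(g)$ that dominates $\Sigma$, and let $r$ be its generic fibre dimension over the $x$-space. By Fact 2.1, $Z$ is a component of $V(g'_1,\dots,g'_{K-r})$ for some linear combinations $g'_i$ of the $g_j$.

Let $Z^\circ$ be the set of points of $Z$ that lie on no other component of this set, and at which the fibre has dimension $r$. It is open and dense in $Z$, so its image contains a dense open subset of $\Sigma$. For generic $x^0$, each root $\varphi$ belonging to $\Sigma$ therefore comes from a point $(x^0,y^0)\in Z^\circ$. Add $r$ affine forms in $y$ to get a system $g'_1,\dots,g'_K$ that has $y^0$ as an isolated zero over $x^0$.

All nearby solutions lie on $Z$, so their $z$-coordinate is $\varphi(x)$. Put $G=g'_1\cdots g'_K$. By Theorem 2.3, a nonzero multiple of $\varphi^K$ equals
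$$\int_\Gamma z^K\,\frac{\det(\partial g'/\partial y)(x,y)}{G(x,y)}\,dy.$$

*A short sum.* Truncate the Taylor series of the integrand at $x^0$ to degree $3Kd$. After multiplication by $G(x^0,y)^{3Kd+1}$, its coefficients are polynomials in $y$ of degree at most $KD(3Kd+2)$. So as $y$ ranges over $\Gamma$, the truncations span a space of dimension at most $(6K^2Dd)^K$. The truncated integral is a linear combination of that many of them.

Expand each determinant into its $K!$ terms. For fixed $y$, a partial derivative of $g'_i$ is a linear combination of $D+1$ evaluations of $g'_i$. Each term is thus a quotient of circuits in $x$ of depth $\Delta_1$ and size $O(SKD)$, and its denominator is nonzero at $x^0$. Apply Lemma 3.6 to the at most $D^K\cdot K!\cdot(6K^2Dd)^K$ terms. ∎

### 3.5 Proof of Theorem 3.3

We may assume that $s$ is large. Take $K=c+1$, $\Delta_1=\Delta+5$, $\rho=\lceil\log s\rceil$ and $\theta=\rho^2$.

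Graphs of polynomials of degree at most $\rho$ over a prime field of size $\Theta(N)$ give sets $S_1,\dots,S_n$ of size $2N$ in a universe of size $O(N^2)$, with pairwise intersections of size at most $\rho$ [NW94]. Take $K$ disjoint tuples of variables $\sigma^{(j)}$, each indexed by this universe, and define
$$\mathcal G_i=\sum_{j=1}^K\omega\bigl(\sigma^{(j)}|_{S_i}\bigr).$$

Given a $1$-tame set, take $P_j\to P$ from Lemma 3.2. Suppose that $P\circ\mathcal G=0$. Substitute the $\mathcal G_i$ into $P$ one at a time, and let $i$ be the first step at which the result becomes zero. Just before this step, call the $i$-th input $z$, and let $x$ denote the variables $\sigma^{(j)}|_{S_i}$. Fix all other variables to constants that keep the polynomial nonzero. We obtain a polynomial map $Y(x,z)$ such that
$$Q=P\circ Y\ne0,\qquad Q(x,\Omega(x))=0.$$

Each coordinate of $Y$ is a sum of at most $K$ polynomials, each of degree at most $3d$ in at most $\rho$ variables. For large $j$, the polynomial $Q_j=P_j\circ Y$ is nonzero. Its zero set is the projection of a system of depth $\Delta+2$, size $2^{O(\rho\log\theta)}$ and degree $D\le3ds^\Delta$. So Lemma 3.7 applies to $Q_j$.

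Write $Q=(z-\Omega)^eQ'$ with $e\ge1$ maximal, and choose $x^0$ with $Q'(x^0,\Omega(x^0))\ne0$. Integrating over a small circle around $\Omega(x^0)$, we get
$$\psi_j(x):=\frac1{2\pi i}\oint z^K\,\frac{\partial_zQ_j}{Q_j}\,dz\ \longrightarrow\ e\,\Omega(x)^K$$
uniformly near $x^0$. The function $\psi_j$ is the sum of the $K$-th powers of the roots of $Q_j$ inside the circle.

Apply Lemma 3.7 to $\psi_j$ at generic points $x^j\to x^0$. The Taylor coefficients converge, so Lemma 3.5 gives
$$(11N)^{-2}\le6K^3D^2d\cdot2^{-\theta/2}.$$
But $N$, $K$, $D$ and $d$ are all $2^{O(\rho)}$, while $\theta=\rho^2$. This is a contradiction. ∎

## 4 Factoring tame polynomials

### 4.1 Closure properties

**Lemma 4.1.** *Suppose the hypotheses below hold with parameters $(c,s,\Delta)$. Then the conclusions hold with size $s^{O(1)}$ and depth $\Delta+O(1)$. The number of auxiliary variables is $c+e$ in (d), and at most $2c+1$ otherwise.*

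* **(a)** *A nonzero limit of tame polynomials is tame. If $P$ is tame, so is $P_{\rm top}$.*
* **(b)** *If $\Sigma$ is $r$-tame, so is the preimage of $\Sigma\times\mathbb C^l$ under any polynomial automorphism of depth two and size $s^{O(1)}$.*
* **(c)** *If $P(x,x')$ is tame and $P(a,x')\ne0$, then $P(a,x')$ is tame.*
* **(d)** *If $\Sigma\subset\mathbb C^n\times\mathbb C^e$ is $(e+1)$-tame, its projection to $\mathbb C^n$ is $1$-tame.*
* **(e)** *Let $Y$ be an $r$-tame algebraic set of pure codimension $r$. If $h$ is tame and vanishes on no component of $Y$, then $Y\cap V(h)$ is $(r+1)$-tame.*
* **(f)** *Let $P(x,t)$ be tame and squarefree, and suppose each irreducible factor involves $t$. The set of $x$ at which $P(x,\cdot)$ has full degree and a repeated root is $1$-tame.*

*Proof.* (a), (b). The operation in (b) preserves basic sets. The first claim in (a) follows from Fact 2.2. For the second, $P_{\rm top}$ is the limit of $t^{-\deg P}P(tx)$ as $t\to\infty$.

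(c) Take $P_j\to P^*$ from Lemma 3.2. For generic $a'$, the polynomial $P^*(a',\cdot)$ is a nonzero limit of equations of basic sets. So it is tame, and hence so is $P(a',\cdot)$. Now let $a'\to a$.

(d) Let $Y\subset\mathbb C^{n+e}$ be basic of dimension $n-1$. For a generic matrix $M$, the kernel of $(x,t)\mapsto x+Mt$ contains no point at infinity of $Y$. The map is then finite on $Y$, so its image is a closed hypersurface. This hypersurface is basic, with $t$ added to the auxiliary variables. The matrix $M$ can be taken arbitrarily small.

(e) Take $Y_j,Y^*$ for $Y$, and $h_j\to h^*$ for $V(h)$, from Lemma 3.2. Translate $h$, $h^*$ and all the $h_j$ by a common small vector. Choose this vector outside a countable union of hypersurfaces, so that $h^*$ vanishes on no component of $Y^*$, and each $h_j$ on no component of $Y_j$. Each $Y_j\cap V(h_j)$ is then basic of codimension $r+1$. By Fact 2.2, it suffices to show that every point $q$ of the new intersection $Y\cap V(h)$ is a limit of points of these sets.

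The set $Y^*\cap V(h^*)$ has codimension at least $r+1$. Choose a linear space $L$ of dimension $r+1$ such that $q$ is isolated in $(q+L)\cap Y^*\cap V(h^*)$. Take $q_j\in Y_j$ tending to $q$. Then $Y_j\cap(q_j+L)$ contains a curve $C_j$ through $q_j$.

Fix a small sphere around $q$. For large $j$, the value $|h_j|$ is bounded away from zero where $C_j$ meets this sphere, since otherwise these points would accumulate in $(q+L)\cap Y^*\cap V(h^*)$. But $h_j(q_j)\to0$. By the minimum modulus principle, $h_j$ has a zero on $C_j$ inside the sphere.

(f) Let $E=\deg_tP$, and let $\ell(x)$ be the leading coefficient. Expanding in the roots of $P$ gives
$$\mathrm{Res}_t\bigl(P(x,t),P(x,t+\delta)\bigr)=\delta^ER(x,\delta),\qquad R(x,0)=\pm\ell^2\,\mathrm{disc}_tP\neq0.$$
For small $\delta\ne0$, the two polynomials are therefore coprime. By (b), (e) and (d), the projection of their common zero set is $1$-tame. It contains every zero of $R(\cdot,\delta)$ at which $\ell\ne0$. Let $\delta\to0$ and use Fact 2.2. ∎

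Every set below is obtained by a bounded number of these operations. From now on, $\mathcal H$ denotes the set of Corollary 3.4 in the relevant ambient space, for sufficiently large parameters $(O(c),s^{O(1)},O(\Delta))$.

### 4.2 The factoring algorithm

In the next theorem, the circuit for $T$ may be much larger than the equations that witness its tameness. It enters the running time only polynomially.

**Theorem 4.2.** *Let $T\in\mathbb Q[x]$ be tame with parameters $(c,s,\Delta)$, where $c\ge1$. Suppose $T$ is given by a constant depth circuit of bit-complexity $S\ge s$. Then its irreducible factors and their multiplicities can be found deterministically in time $\mathrm{poly}(S)\,s^{c^2\mathrm{polylog}\,s}$. The factors are output as constant depth circuits of bit-complexity $\mathrm{poly}(S)$.*

*Proof.* Assume that $T$ is nonconstant. Call a triple $(a,b,b')$ *faithful* if $T_{\rm top}(b)\neq0$ and the substitution $x=a+t'b'+tb$ takes the distinct irreducible factors of $T$ to pairwise nonassociate irreducibles of $\mathbb Q[t',t]$.

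*A faithful triple exists in $\mathcal H^3$.* By Lemma 4.1(a), some $b\in\mathcal H$ has $T_{\rm top}(b)\ne0$. By (b) and (f), the polynomial $\Theta(x)=\mathrm{disc}_t\,T_{\rm red}(x+tb)$ is tame. If $\Theta$ is nonconstant, the same argument gives $b'\in\mathcal H$ with $\Theta_{\rm top}(b')\ne0$, and then $a\in\mathcal H$ such that $\Theta_{\rm red}(a+t'b')$ is squarefree. By Theorem 2.4, the line $a+t'b'$ then induces a surjection onto $\pi_1(\mathbb C^n\setminus V(\Theta))$. If $\Theta$ is constant, this group is trivial and any $a,b'$ will do.

Over the complement of $V(\Theta)$, the zero set of $T_{\rm red}(x+tb)$ is a covering space. Its connected components correspond to the complex irreducible factors of $T$. Each of them stays connected over the line. So these factors restrict to distinct irreducibles over $\mathbb C$. Restriction commutes with Galois conjugation, and hence the triple is faithful.

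*Finding one.* Factor $T(a+t'b'+tb)$ for every triple in $\mathcal H^3$. First maximize the degree in $t$, which ensures $T_{\rm top}(b)\neq0$. Next maximize the $t$-degree of the squarefree part, which ensures that $T_{\rm red}$ stays squarefree. Finally minimize the number of distinct factors. The resulting triple is faithful.

Choose a small integer $t'$ at which the squarefree part stays squarefree in $t$, and translate $a+t'b'$ to the origin. For each irreducible factor $\Phi$, scaled so that $\Phi_{\rm top}(b)=1$, we now know its multiplicity $\mu$ and the polynomial $\varphi(t)=\Phi(tb)$.

*Lifting.* We use power sums, in the spirit of [AW24, BKRRSS25]. Put $P=T(x+tb)$, $P_0=T(tb)$ and $e=\deg\varphi$. For $r\le e$, let $p_r(x)$ be the $r$-th power sum of the roots in $t$ of $\Phi(x+tb)$. It is a polynomial of degree at most $r$. For small $x$, integration around the roots of $\varphi$ gives
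$$\mu\,p_r=\frac1{2\pi i}\oint t^r\frac{\partial_tP}{P}\,dt=\sum_{j\ge0}\frac1{2\pi i}\oint\frac{t^r\,\partial_tP\,(P_0-P)^j}{P_0^{j+1}}\,dt.$$
The $j$-th term has order at least $j$ in $x$. So we keep only $j\le r$ and truncate to degree $r$.

Each integral is a linear functional of its numerator, viewed as a polynomial in $t$. This functional is rational, and it can be computed by partial fractions from the coprime factorization $P_0=\varphi^\mu\cdot(P_0/\varphi^\mu)$. Interpolation turns it into a linear combination of evaluations. This gives constant depth circuits for the $p_r$.

Finally, $\Phi(x)$ is the coefficient of $\tau^e$ in $\exp(-\sum_{r\le e}p_r\tau^r/r)$. Truncate the exponential and interpolate. ∎

## 5 Computing the componentsAssume $c\le n$. Put $D=s^\Delta$ and $F_j=x_0^Df_j(x/x_0)$. These forms have constant depth circuits of size $s^{O(1)}$. Let $X=V(F_1,\dots,F_m)\subset\mathbb P^n$. We want the components of $X$ that are not contained in $\{x_0=0\}$.

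For $k\le c$, introduce variables $\lambda_{ij}$ and $\epsilon$, and put
$$G_i=\sum_j\lambda_{ij}F_j,\qquad G_i^\epsilon=G_i+\epsilon x_i^D\qquad(1\le i\le k),$$
$$R_k(\epsilon,\lambda,v)=\mathrm{Res}_y\bigl(G_1^\epsilon(y\cdot v),\dots,G_k^\epsilon(y\cdot v)\bigr).$$
This polynomial is nonzero, since its top coefficient in $\epsilon$ is $1$ when $v_1,\dots,v_k$ are the unit vectors $e_1,\dots,e_k$. Let $T_k(\lambda,v)$ be its lowest nonzero coefficient in $\epsilon$.

**Algorithm 1 (Components of codimension at most $c$).** Start with an empty list $\mathcal L$. For $k=1,\dots,c$, do the following.

1. Build a circuit for $R_k$ using Lemma 2.5. Find $a\in\mathcal H$ that minimizes the order of $R_k(\epsilon,a)$ in $\epsilon$. Extract the coefficient of that order as $T_k$.
2. Factor $T_k$ using Theorem 4.2.
3. Discard each factor whose value at $a$ changes when the $\lambda$-coordinates of $a$ are doubled.
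4. Each remaining factor is a Chow form $\mathrm{Ch}_W$. Discard it if $W\subseteq\{x_0=0\}$, or if $W\subseteq Z$ for some $Z\in\mathcal L$ of smaller codimension. Otherwise add it to $\mathcal L$, with its multiplicity in $T_k$.

At the end, return $\mathcal L$.

The analysis uses two lemmas, which are proved in Section 5.3.

**Lemma 5.1 (Candidates).** *The polynomial $T_k$ is tame with $2k$ auxiliary variables. Each irreducible factor of $T_k$ over $\mathbb Q$ that does not involve $\lambda$ is the Chow form of a $\mathbb Q$-irreducible $W\subseteq X$ of codimension $k$, and $\hat W$ is $k$-tame. Every $\mathbb Q$-irreducible component of $X$ of codimension $k$ occurs in this way, with exponent equal to its multiplicity.*

For such a factor $\Phi=\mathrm{Ch}_W$, and for $u=(u_0,\dots,u_k)\in(\mathbb C^{n+1})^{k+1}$, define
$$\pi_l(v)=\sum_{i=1}^k\frac{\partial\Phi}{\partial v_{i,l}}(v)\,v_i\quad(0\le l\le n),\qquad v_u(\tau)=(u_0+\tau u_1,\,u_2,\dots,u_k).$$

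**Lemma 5.2 (Containment test).** *Let $h(x,w)$ be a tame rational polynomial that is homogeneous of positive degree in $x$. The following are equivalent.*

1. *$h(x,w)=0$ for all $x\in\hat W$ and all $w$.*
2. *For all $u\in\mathcal H$, $w\in\mathcal H$ and $l$, the polynomial $\Phi(v_u(\tau))$ divides $h(\pi_l(v_u(\tau)),w)$ in $\mathbb Q[\tau]$.*

Step 4 applies this test with $h=x_0$ and with $h=\mathrm{Ch}_Z(x,w)$. By Fact 2.6, the latter decides whether $W\subseteq Z$.

### 5.1 Proof of correctness and running time

*Proof of Theorem 1.1.* Since $T_k$ is tame, it is nonzero somewhere on $\mathcal H$. So Step 1 finds $T_k$, together with a point $a$ where it is nonzero.

The polynomial $R_k$ is homogeneous in $(\epsilon,\lambda)$, so $T_k$ and its factors are homogeneous in $\lambda$. Step 3 therefore keeps exactly the factors that do not involve $\lambda$. By Lemma 5.1, these include all components of codimension $k$, with the right multiplicities. All of them are tame, being factors of $T_k$.

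A candidate $W$ that is not at infinity fails to be a component exactly when it lies in a component of smaller codimension. By induction, all such larger components are already in $\mathcal L$. So Step 4 is correct.

By Lemma 2.5, the circuits for $R_k$ and $T_k$ have constant depth and bit-complexity $s^{O(c^2)}$. Theorem 4.2 gives the same bounds for the factors. Each Chow form is built from the original input, so neither depth nor size accumulates with $k$. Each containment test consists of $(n+1)|\mathcal H|^2$ univariate divisions, and each division takes time $s^{O(c^2)}$. The total time is $s^{c^2\mathrm{polylog}\,s}$. ∎

### 5.2 Deciding solvability

For solvability, we can leave the seed of the generator symbolic.

*Proof of Theorem 1.2.* Take $\mathcal G$ from Theorem 3.3, with parameters $(O(m),s^{O(1)},O(\Delta))$ and $mn$ outputs. Read the outputs as vectors $u_1(\sigma),\dots,u_m(\sigma)\in\mathbb C^n$. We claim that the input system is solvable if and only if the system
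$$f_j\bigl(t_1u_1(\sigma)+\dots+t_mu_m(\sigma)\bigr)=0\qquad(1\le j\le m)\tag{3}$$
is solvable in $(t,\sigma)$. One direction is immediate.

For the other, let $Z\subset\mathbb P^n$ be the closure of a $\mathbb Q$-irreducible component of $V(f_1,\dots,f_m)$. Its codimension $k$ is at most $m$. Since $Z$ meets the hyperplane at infinity properly, the polynomial
$$\Psi(u)=\mathrm{Ch}_Z\bigl((0,u_1),\dots,(0,u_k)\bigr)$$
is nonzero. It is tame by Lemmas 5.1 and 4.1(c), so $\Psi(u(\sigma))\ne0$ for some $\sigma$.

For this $\sigma$, consider the projective $k$-plane spanned by $(1,0,\dots,0)$ and the points $(0,u_i(\sigma))$ with $i\le k$. It meets $Z$, and it does not do so at infinity. An intersection point solves (3).

The system (3) has $m\,\mathrm{polylog}\,s$ variables and degree $s^{O(1)}$. Write it out densely by interpolation and apply [Ren92]. ∎

### 5.3 Proof of structural lemmas

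*Proof of Lemma 5.1.* Write $R_k=\epsilon^\alpha R'$, with $R'|_{\epsilon=0}=T_k$. For small $\epsilon\ne0$, the zero set of $R'(\epsilon,\cdot)$ is basic. Indeed, it is defined by the existence of $y,y'\in\mathbb C^k$ such that $\sum y_iy'_i=1$ and $G_i^\epsilon(y\cdot v)=0$ for all $i$. So $T_k$ is tame by Fact 2.2.

Now specialize $\lambda$ to algebraically independent complex numbers. This changes neither $\alpha$ nor the exponent in $T_k$ of any irreducible $\Phi\in\mathbb Q[v]$.

*The limit variety.* Let $\mathcal W$ be the union of those components of $V(G^\epsilon_1,\dots,G^\epsilon_k)\subset\mathbb P^n\times\mathbb C$ that dominate the $\epsilon$-line. All components of this zero set have dimension at least $n-k+1$.

For all but finitely many $\epsilon$, the fibre of the zero set equals $\mathcal W_\epsilon$. It also misses some $(k-1)$-plane, because $R_k\neq0$. Hence $\mathcal W$ has pure dimension $n-k+1$, and every fibre $\mathcal W_\epsilon$ has pure codimension $k$. Apply Fact 2.2 to the function $\epsilon$ on the cone of $\mathcal W$. It shows that $\hat{\mathcal W}_0$ is approximated by the basic sets $\hat{\mathcal W}_\epsilon$, so it is $k$-tame.

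Let $\mathcal W'$ be a component of $\mathcal W$, and consider the set $\{(v,\epsilon):v\in A(\mathcal W'_\epsilon)\}$. It is the projection along $\mathbb P^{k-1}$ of the irreducible variety $\{(y,v,\epsilon):y\cdot v\in\hat{\mathcal W}'_\epsilon\}$. By Fact 2.6, it is an irreducible hypersurface that dominates the $\epsilon$-line.

The union of these hypersurfaces agrees with $V(R')$ outside finitely many values of $\epsilon$. Also, $V(R')$ does not contain the hyperplane $\epsilon=0$. Therefore
$$V(T_k)=A(\mathcal W_0).$$

*Rational factors.* By this identity and Fact 2.6, an irreducible $\Phi\in\mathbb Q[v]$ dividing $T_k$ is the Chow form of a $\mathbb Q$-irreducible $W\subseteq\mathcal W_0$. At a point of $W$ with algebraic coordinates, the equation $\sum_j\lambda_{1j}F_j=0$ forces every $F_j$ to vanish. Such points are dense in $W$, so $W\subseteq X$.

*Components occur.* Let $Z$ be a complex component of $X$ of codimension $k$. By Fact 2.1, it is a component of $V(G_1,\dots,G_k)$. A component of $V(G^\epsilon)$ containing $Z\times\{0\}$ has dimension greater than $\dim Z$, so it cannot lie over $\epsilon=0$. Thus $Z\subseteq\mathcal W_0$.

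*Exponents.* Let $\mu$ be the multiplicity of $Z$. Choose a generic $u$, and let $\Pi$ be the $k$-plane it spans, with coordinates given by $u$.

Under the substitution $v=v_u(\tau)$, the complex irreducible factors of $T_k$ become distinct irreducibles of $\mathbb C[u,\tau]$ that involve $\tau$. For generic $u$, they are therefore squarefree and pairwise coprime as polynomials in $\tau$. Moreover, $\mathcal W_0\cap\Pi$ is finite, and its points $p$ have distinct finite ratios $p_1/p_0$.

Pick $z\in Z\cap\Pi$. The exponent of $\mathrm{Ch}_Z$ in $T_k$ is the order of $T_k(v_u(\tau))$ at $\tau=z_1/z_0$. By Rouché's theorem, this order is the number of nearby roots of $R'(\epsilon,v_u(\tau))$ for small $\epsilon\neq0$. By compactness, all points of $\mathcal W_\epsilon\cap\Pi$ lie near $\mathcal W_0\cap\Pi$. So by (P1), this number counts the zeros of $G^\epsilon|_\Pi$ near $z$. By Theorem 2.3, it equals $\dim\mathcal O_{\Pi,z}/(G_1,\dots,G_k)$.

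Near a general point of $Z$, the sheaf $\mathcal O_{\mathbb P^n}/(G_1,\dots,G_k)$ has a filtration with $\mu$ quotients, each isomorphic to $\mathcal O_Z$. The equations of the transversal plane $\Pi$ form a regular sequence that generates the maximal ideal of $\mathcal O_{Z,z}$. Restricting to $\Pi$ is therefore exact on this filtration, and the dimension above is $\mu$. ∎

*Proof of Lemma 5.2.* Suppose $\Phi(v)=0$, and choose $y\ne0$ with $z=y\cdot v\in\hat W$. Whenever $y\cdot v'=0$, the whole line $v+tv'$ lies in $V(\Phi)$. So the gradient of $\Phi$ at $v$ has the form $\partial\Phi/\partial v_{i,l}=y_i\eta_l$ for some vector $\eta$, and
$$\pi_l(v)=\eta_l\,z\in\hat W.\tag{4}$$

Assume statement 1. By (4), the polynomial $h(\pi_l(v),w)$ vanishes on $V(\Phi)$. It is therefore divisible by the squarefree polynomial $\Phi$, and statement 2 follows.

Now assume that statement 1 fails. Since $W$ is $\mathbb Q$-irreducible, there is a rational $w^0$ such that $h(\cdot,w^0)$ vanishes on no complex component of $\hat W$. By Lemma 4.1(c) and (e), the set $Y=\hat W\cap V(h(\cdot,w^0))$ is $(k+1)$-tame. By Lemma 4.1(b), (f) and (d), each of the following three sets of tuples $u$ is $1$-tame:

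* those with $\Phi(u_1,\dots,u_k)=0$, where this value is the leading coefficient of $\Phi(v_u(\tau))$;
* those for which $\Phi(v_u(\tau))$ has full degree and a repeated root;
* those for which $u_0+\sum_{i\ge1}t_iu_i\in Y$ for some $t\in\mathbb C^k$.

Choose $u\in\mathcal H$ outside all three, and let $\tau$ be a root of $\Phi(v_u(\tau))$. Take $y$, $z$ and $\eta$ as above for $v=v_u(\tau)$.

Avoiding the first set forces $y_1\ne0$, so we may scale $y$ to have $y_1=1$. Avoiding the second gives $\eta_l\ne0$ for some $l$. Avoiding the third gives $h(z,w^0)\ne0$. By Lemma 4.1(c), some $w\in\mathcal H$ then has $h(z,w)\neq0$. By (4) and homogeneity, $h(\pi_l(v_u(\tau)),w)\ne0$ at this root. So statement 2 fails. ∎

## 6 Open problems

* Can $c^2$ be replaced by $c$ in Theorem 1.1, if general circuits are allowed as output? Our generator already has nearly linear seed length. The loss comes from evaluating it on a grid whose side is exponential in $c$.
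* Does Theorem 3.3 hold in small characteristic? There the multiplicity in the residue formula may be zero in the field.
* For sparse inputs and constant $c$, can the components be found in deterministic polynomial time?

## A Deferred proofs

### Resultants in constant depth

*Proof of Lemma 2.5.* As in [AGS26], we deform to a trivial system and apply (P2). We compute the logarithm of the resultant by traces, as in [MS11].

For $j\le k$, let $\rho_j(t)$ be the resultant of $y_1^D-th_1,\dots,y_j^D-th_j$, restricted to $y_{j+1}=\dots=y_k=0$. Put $\rho_0=1$. We have $\rho_j(0)=1$. With $E=kD^{k-1}$, the coefficient of $t^E$ in $\rho_k$ is $(-1)^E\,\mathrm{Res}(h_1,\dots,h_k)$.

Fix $j$, and set $y_j=1$ and all later variables to zero. Put $g_i=y_i^D-th_i$ for $i<j$. For any numerical choice of the $h_i$, all zeros of $g$ tend to the origin as $t\to0$. Apply (P2), and then Theorem 2.3, whose cycle here is a torus. Expanding the integrand shows that $\log\rho_j-D\log\rho_{j-1}$ is the coefficient of $(y_1\cdots y_{j-1})^{-1}$ in
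$$\log(1-th_j)\cdot\det(\partial g/\partial y)\cdot\prod_{i<j}\sum_{a\ge0}t^ah_i^a\,y_i^{-D(a+1)}.$$
Here the logarithms are the formal natural ones.

Modulo $t^{E+1}$, each series can be cut off after the $t^E$ term. After clearing the monomial denominator, we need one coefficient of a polynomial of degree $(kDE)^{O(1)}$ in fewer than $k$ variables. Interpolation uses $(kDE)^{O(k)}=(kD)^{O(k^2)}$ points, and the determinant has at most $k!$ terms.

A linear combination over $j$ now gives $\log\rho_k$ modulo $t^{E+1}$. Apply the truncated exponential and extract the coefficient of $t^E$. The depth is an absolute constant. ∎

### Limits to improvement

*Proof of Proposition 1.4.* (1) Under ETH, satisfiability of 3-CNFs with $n$ variables and $O(n)$ clauses cannot be decided in time $2^{o(n)}$ [IPZ01]. Use the equations $x_i^2-x_i=0$, together with one equation of degree at most three for each clause. Then $m=O(n)$, and we may take $c=n$.

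(2) Let $M(x)$ be an $r\times r$ matrix of affine forms, with $r\ge2$. In two further variables $y,z$, take all monomials of degree $r$, together with the polynomials
$$\sum_{j=1}^rM_{ij}(x)\,y^{j-1}z^{r-j}\qquad(1\le i\le r).$$
Their zero set is $\{y=z=0\}$. The local ring of the system along this component is the quotient of $\mathbb Q(x)[y,z]/(y,z)^r$ by the $\mathbb Q(x)$-span of the displayed polynomials. Its length is $\binom{r+1}2-\operatorname{rank}M$, which determines whether $\det M=0$. ∎
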